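\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{tthm}{Main Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\def\p{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\Mt{\widetilde M}

\begin{document}
\title[Generic Torelli for Calabi-Yau complete intersections]{The generic Torelli theorem for Calabi-Yau complete intersection threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
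We study the five families of Calabi-Yau threefolds that are complete intersections in a projective space, and the family of smooth double octics. We prove that a very general member of any of these families is determined by its rational Hodge structure among all Calabi-Yau threefolds with $b_2=1$. In particular a very general web of quadrics in $\p^7$ is determined by the Hodge structure of its base locus. The proof uses degenerations governed by a K3 surface of Picard number one.
\end{abstract}
\maketitle

\section*{Introduction}

A web of quadrics in $\p^7$ gives two threefolds with trivial canonical class: its base locus, and the double octic defined by its determinant. Micha\l ek \cite{Mi} proved that they are birational for a general web containing a plane, and observed that they are not birational for a general web. In the second case the base locus and the resolved double octic still have the same rational Hodge structure on $H^3$ \cite[thm. 5.7]{Na}. This leads to the Torelli problem: does the Hodge structure determine the web, and which other threefolds can share it?

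We work over $\C$. A \emph{Calabi-Yau threefold} is a smooth projective threefold with trivial canonical bundle and $h^1(\cO)=h^2(\cO)=0$. \emph{Very general} means outside a countable union of proper closed subsets. Our result is the following.

\begin{tthm}
Let $X$ be a very general complete intersection threefold of multidegree $(5)$, $(2,4)$, $(3,3)$, $(2,2,3)$ or $(2,2,2,2)$, or the double cover of $\p^3$ branched along a very general octic. Let $X'$ be any Calabi-Yau threefold with $b_2(X')=1$. If the Hodge structures $H^3(X,\Q)$ and $H^3(X',\Q)$ are isomorphic, then $X'\cong X$.
\end{tthm}

Taking $X'$ in the family of $X$ we obtain the generic Torelli theorem for all Calabi-Yau complete intersection threefolds in projective space. We do not assume that $X'$ is a deformation of $X$, or that the isomorphism respects the lattices or the polarizations. The closest earlier result is due to Voisin \cite{V1}.

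\begin{thm}
A smooth quintic threefold with the same rational Hodge structure as a very general quintic $X$ is isomorphic to $X$.
\end{thm}

As far as we know, the other five families were open, and for the quintic $X'$ had to be a quintic. Donagi's method \cite{Do} excludes the Calabi-Yau case, and its extension \cite{V2} treats Calabi-Yau hypersurfaces of large dimension. Torelli theorems for some Calabi-Yau threefolds with few moduli are proved in \cite{Us,HK,CD,SX}. The generic Torelli theorem fails for certain other Calabi-Yau threefolds with $b_2=1$ \cite{OR,BCP}.

We compute the degree of the period map at the boundary. This idea is due to Friedman and Smith \cite{Fr,FS}. The degenerations that we use go back to Tyurin \cite{Ty}, and those with Picard number one were studied by Lee \cite{Le}. The main difficulty is that the degeneration of $X'$ is known only through its Hodge structure. We show that this is enough to write down equations for its central fibre. That fibre has a $\Gm$-action, as happens for type II pairs in \cite{ABB}, and we describe it in the manner of \cite{AH}.

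In the first section we construct families of threefolds from a K3 surface and study their singular members and periods.

In the second section we use the minimal model program to classify the degenerations whose limit Hodge structure comes from a K3 surface of Picard number one.

In the third section we show that equality of Hodge structures defines an isomorphism between two of the parameter spaces of the first section. We then prove that it is the identity.

\section{Threefolds associated to a K3 surface}

Let $(S,h)$ be a general primitively polarized K3 surface of degree $h^2=2d$. The ring $R=\bigoplus_k H^0(S,kh)$ is Gorenstein of dimension three. Let $T^1=\bigoplus_j T^1_j$ be its module of first order deformations. Then $T^1_0$ is the $19$-dimensional space of deformations of $(S,h)$, and $T^1_{-j}=H^1(S,T_S(-jh))$ for $j>0$.

\begin{prop}\label{table}
The nonzero terms of the sequence $\dim T^1_{-1},\dim T^1_{-2},\dots$ are
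\[
\begin{array}{c|c|c|c|c|c}
2d&2&4&6&8&10\\ \hline
&18,15,10,6,3,1&16,10,4,1&14,6,1&12,3&10,1
\end{array}
\]
and the single terms $8,6,4,3,1$ for $2d=12,14,16,18,22$ respectively. In the other degrees $T^1_{<0}=0$. The deformations of negative weight are unobstructed.
\end{prop}
\begin{proof}
For $2d\le 8$ the ring $R$ is a complete intersection and the numbers are read from the Jacobian matrix. Let $2d\ge10$. For $j\geq 2$ see \cite[\S1]{Kn}. For $j=1$ use Riemann-Roch and \cite[5.2]{Be2}, except in degree $22$, where we use \cite[prop. 4.3]{CLM} and \cite[cor. 2.8]{CDS}.

By the main theorem of \cite{Be2}, the prime Fano threefolds $Y$ with anticanonical divisor $S$ form a family of dimension $h^{2,1}(Y)$. This is $10,7,5,3,2,0$ for $2d=10,12,14,16,18,22$. The anticanonical ring of $Y$ is a deformation of $R$ of negative weight. So the base of the versal deformation of negative weight \cite{Pi} has dimension at least $h^{2,1}(Y)+1=\dim T^1_{<0}$.
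\end{proof}

For $a\ge1$ put $V_a=\bigoplus_{i\ge1}T^1_{-ia}$. Given $\varphi=(\varphi_i)\in V_a$ and $\psi=(\psi_j)\in V_b$, we pull back the versal family over $T^1_{<0}$ by
\[(x,y)\mapsto \textstyle\sum\varphi_ix^i+\sum\psi_jy^j.\]
We get a graded algebra $R_{\varphi,\psi}$, flat over $\C[x,y]$, where $\deg x=a$ and $\deg y=b$. We lift $R_{a+b}$ linearly to polynomials in the generators of $R$. For $g\in R_{a+b}$ we consider the threefold
\[\Proj R_{\varphi,\psi}/(xy-g).\]
If $S$ is a complete intersection $\{f_\nu(s)=0\}$, its equations are
\begin{equation}\label{eqs}
f_\nu(s)+\varphi^\nu(s,x)+\psi^\nu(s,y)=0,\qquad xy=g(s).
\end{equation}

Now let $S=S_o$ vary over a smooth variety $B\ni o$, \'etale over the moduli stack. The data $(\varphi,\psi,g)$ form a vector bundle $\cN$ over $B$. The torus $G=\Gm^2$ acts on $\cN$ by rescaling $x$ and $y$. The weights of $\varphi_i,\psi_j,g$ are $(i,0),(0,j),(-1,-1)$. The quotient
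\[M=\cN/\!\!/G\]
is a bundle of normal cones over $B$, and we identify $B$ with the set of vertices. We say that $M$ has \emph{type} $(2d;a,b)$. All statements about $M$ and $\cN$ are made over a neighbourhood of $o\in M$. The residue of $dx\wedge dy/(xy-g)$, multiplied by a generator of the relative canonical module of the versal family, gives a $G$-invariant generator $\Omega$ of the dualizing sheaves.

Eliminating the variables that occur linearly in (\ref{eqs}) we find the six families of the main theorem:
\begin{equation}\label{six}
{\small
\begin{array}{c|c|c|c|c|c|c}
X&(5)&(2,4)&(3,3)&(2,2,3)&(2,2,2,2)&\text{double octic}\\ \hline
\text{type}&(6;2,3)&(6;1,3)&(6;1,2)&(6;1,1)&(8;1,1)&(4;4,4)\\
h^{2,1}&101&89&73&73&65&149
\end{array}}
\end{equation}

\begin{lem}\label{lift}
Let $A$ be a graded Cohen-Macaulay algebra of dimension four such that $A_1$ has finitely many common zeros on $X=\Proj A$. Then formal deformations of $X$ correspond bijectively to graded formal deformations of $A$. If $X$ is smooth, then $\Gm$ acts freely on $\Spec A\setminus\{0\}$.
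\end{lem}
\begin{proof}
Let $U\subset X$ be the complement of the common zeros. By depth, $H^0(U,\cO(k))=A_k$ and $H^1(U,\cO(k))=0$ for all $k$, and $H^1(\cO_X)=H^2(\cO_X)=0$. Choose $n$ such that $\cO_X(n)$ is invertible. It extends uniquely to any infinitesimal deformation of $X$. On $U$ its root $\cO(1)$ extends uniquely too, as we are in characteristic zero. The sections of the powers of this extension form the required flat deformation of $A$. If $X$ is smooth, then $\cO_U(1)$ extends to a line bundle on $X$ with section ring $A$.
\end{proof}

\begin{prop}\label{versal}
The family of graded algebras over $\cN$ is versal at every point. If it has a smooth member $X$, then $V_a\ne0$, $V_b\neq0$ and
\begin{equation}\label{h21}
h^{2,1}(X)=\dim M=19+\dim V_a+\dim V_b+d(a+b)^2.
\end{equation}
If $m\in M$ is a free closed orbit and $X_m$ has canonical singularities, then the Kodaira-Spencer map at $m$ is bijective.
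\end{prop}
\begin{proof}
Consider $A=R\otimes\C[x,y]/(xy)$. By the K\"unneth formula
\[T^1(A)_0=T^1_0\oplus V_a\oplus V_b\oplus R_{a+b}.\]
This is the tangent space of $\cN$, so $\cN$ is miniversal at the origin. The locus where versality fails is closed and $G$-invariant, so its image in $M$ is closed and misses $o$. Since $S$ has no vector fields, the derivations of $A$ of degree zero are spanned by $x\partial_x$, $y\partial_y$ and the Euler derivation. Hence $[\cN/G]$ is smooth of relative dimension zero over the stack of graded algebras taken modulo scalars. A polarized threefold with canonical singularities and $K=0$ is not uniruled, so it has finitely many automorphisms. With lemma \ref{lift} this gives the last statement and the formula.

It remains to exclude $V_a=0$. In that case the hypersurface $y=0$ in the affine cone over $X$ is $\Spec R[x]/(g)$. The cone is smooth where $x\neq0$, by lemma \ref{lift}, so $R/(g)$ has at most three generators. But $R$ needs at least four, all of degree less than $a+b$ (for $2d=2$ note that $a\geq7$).
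\end{proof}

Substituting the numbers of proposition \ref{table} in (\ref{h21}) we get the following list.

\begin{cor}\label{list}
Up to the order of $a$ and $b$, the types for which $h^{2,1}$ takes one of the values in (\ref{six}) are the six types in (\ref{six}) and
\[(4;1,1),\ (4;1,4),\ (4;2,2),\ (8;1,2),\ (8;2,2),\ (10;2,2),\ (22;1,1).\]
\end{cor}

We call these thirteen types \emph{admissible}. For the rest of this section $M$ is of admissible type.

\subsection{The boundary divisor}

The set $M\setminus B$ is the geometric quotient of $\{\varphi\ne0,\psi\ne0,g\ne0\}$, and $G$ acts freely there outside codimension two. The fundamental group of a fibre of this set over $B$ is generated by loops in those of $V_a,V_b$ that are one-dimensional, and these loops lie in orbits of $G$. Therefore \emph{the smooth locus of the germ $(M,o)$ is simply connected}.

Let $\Mt$ be the quotient of $\{(\varphi,\psi,g,t)\mid \varphi,\psi,g\neq0\}$ by $G\times\Gm$, where the last factor rescales $g$ and $t$ inversely. We map it to $M$ by $(\varphi,\psi,tg)$. It is the normalized blow-up of the ideal $I_k$ generated by the invariants of degree $k$ in $g$, for $k$ sufficiently divisible. It has quotient singularities. The exceptional divisor $D=\{t=0\}$ has fibre
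\[D_o=\p(V_a)\times\p(V_b)\times\p(R_{a+b})\]
over $o$, where the first two factors are weighted projective spaces.

For $t=0$ the threefold is $Y_\varphi\cup_SY_\psi$, where $Y_\varphi=\{y=0\}$ and $Y_\psi=\{x=0\}$. By the Morse lemma with parameters, near $S$ the family is locally
\begin{equation}\label{neck}
x'y'=t\,\tilde g,\qquad \tilde g=g|_S+O(t),
\end{equation}
with $\tilde g$ independent of $x'$ and $y'$. Let $\Delta_a\subset\p(V_a)$ be the divisorial part of the locus where $Y_\varphi$ is singular. Let $S^\vee\subset\p(R_{a+b})$ be the dual hypersurface of $S$, which parameterizes singular curves $C_g=\{g=0\}\subset S$.

\begin{lem}\label{can}
If $\varphi\neq0$, then $Y_\varphi$ has canonical singularities. So does $X_m$ for $m\in M\setminus B$ near $o$.
\end{lem}
\begin{proof}
The smooth surface $S$ is an ample anticanonical Cartier divisor on $Y_\varphi$. So $Y_\varphi$ is a normal Gorenstein Fano threefold with isolated singularities. By \cite{Is}, such a threefold has rational singularities or is a projective cone over a normal K3 or abelian surface. In the second case $S$ is a section of the cone that avoids the vertex. Then the ring of $Y_\varphi$ is the trivial deformation $R[x]$. This is impossible, as the first nonzero $\varphi_i$ is a nonzero element of $T^1$.

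Rational Gorenstein singularities are canonical and remain so under small deformations. For $t\neq0$ the singularities (\ref{neck}) are of type $cA$. As $D_o$ is compact, the second statement follows.
\end{proof}

By a \emph{node} we mean the singularity $\{q=0\}\subset\C^4$, with $q$ a nondegenerate quadratic form, or its quotient by $\pm1$. Its deformations are $\{q=c\}$, and we call $c$ the smoothing parameter.

\begin{lem}\label{nodes}
Near every point of $D_o$ outside a subset of codimension two, $\Mt$ is smooth and carries the family. The fibres with $t\ne0$ have only nodes, and their smoothing parameters are submersions. Outside this subset, the closure of the locus of singular fibres with $t\neq 0$ meets $D_o$ in the union of the inverse images of $\Delta_a$, $\Delta_b$ and $S^\vee$.
\end{lem}
\begin{proof}
The stabilizers are trivial when $\varphi_1\ne0$ and $\psi_1\ne0$. Near $S$ we use (\ref{neck}): outside codimension two, $C_g$ has at most one ordinary double point. It remains to show that outside codimension two $Y_\varphi$ has only nodes, with submersive smoothing parameters.

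For $(2d,a)=(4,4),(6,3),(10,2),(22,1)$ the space $\p(V_a)$ is a point. By \cite{Be2} the corresponding $Y_\varphi$ is a smooth Fano threefold of index $a$.

In the other cases $a\le2$ and $Y_\varphi$ is a complete intersection in $\p(1,\dots,1,a)$. As $S$ is general, we may count codimensions in the space of all systems of equations. These generate the $1$-jets at each point with $s\ne0$. So the pairs (system, singular point of corank one) form a smooth variety of dimension one less than the space of systems, and larger corank occurs in codimension at least two. By generic smoothness this variety is immersed over the general point of any divisor in its image. This says that the Hessian is nondegenerate. The parameters $\varphi$ move the values of the equations freely at points with $s\neq0$ and $x\neq0$, so the smoothing parameter is a submersion.

The point $s=0$ is special only for $a=2$. For $2d=8$ it lies on $Y_\varphi$ only if $\varphi=0$. For $2d=4,6$ it lies on $Y_\varphi$ when the constant term of the affine equation of even degree vanishes. In general it is then a quadric cone modulo $\pm1$, smoothed by this constant term.
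\end{proof}

\subsection{Periods near the boundary}

We use the following facts about a semistable degeneration of Calabi-Yau threefolds over a disc with coordinate $\tau$ (see \cite{St}). Let $N$ be the logarithm of the monodromy and let $\Omega$ generate $F^3$ of the canonical extension. The limit of $\Omega$ lies in $W_{k+1}$ exactly when $\Omega$ has zero residue along all intersections of $k$ components, for $k\geq2$. If it lies in $W_4$, its class in $\Gr^W_4$ is given by its residues $\omega_i$ along the double surfaces. In that case, integrating over the necks gives
\[\|\Omega\|^2=\mathrm{const}\cdot\textstyle\sum_i\|\omega_i\|^2\,\log|\tau|^{-1}+O(1).\]
We write $T(S)$ for the rational transcendental Hodge structure of $S$. An \emph{arc} is a holomorphic disc in $M$ whose general member is smooth.

\begin{prop}\label{arcs}
Consider an arc with centre $m$ near $o$.
\begin{enumerate}
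\item If $m\notin B$, then $\|\Omega\|$ is bounded.
\item If $m\in B$ and $I_k$ has order $ke$ along the arc, then $\|\Omega\|^2\sim \kappa(m)\,e\log|\tau|^{-1}$, where $\kappa$ is a positive continuous function on $B$. The smallest rational Hodge substructure of $\Gr_4^W$ containing the class of $\Omega$ is $T(S_m)(-1)$.
\item If moreover $\Pic S_m=\Z$ and the arc meets $D$ at a point where $Y_\varphi$, $Y_\psi$ and $C_g$ are smooth, then $N^2=0$, $\Gr^W_4=T(S_m)(-1)$ and
\[\Gr_3^W=H^3(Y_\varphi)\oplus H^3(Y_\psi)\oplus H^1(C_g)(-1).\]
\end{enumerate}
\end{prop}
\begin{proof}
After a base change the arc lifts to $(\varphi,\psi,g,t)$. In case (1) the central fibre is canonical, so by inversion of adjunction it is the only log canonical centre. Thus $\Omega$ has no residues along double surfaces of a semistable model. In case (2) the only additional centre is $S_m$, by lemma \ref{can}, and at its general point the family is $x'y'=\tau^e$. So there are $e$ nonzero residues, each equal to the $2$-form of $S_m$. In case (3) it is enough to consider an arc transversal to $D$. It has a semistable model with central fibre $Y_\varphi\cup\mathrm{Bl}_{C_g}Y_\psi$.
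\end{proof}

\begin{prop}\label{imm}
Let $m$ be a general point of a prime divisor $E$ of the germ $(M,o)$. The monodromy around $E$ is unipotent, and it is trivial if and only if $X_m$ is smooth. The periods of $\Omega$ over the invariant cycles are holomorphic near $m$. They define an immersion of a neighbourhood of $m$ in a projective space.
\end{prop}
\begin{proof}
The strict transform of $E$ is $\Q$-Cartier and meets $D_o$. So it contains a point where lemma \ref{nodes} applies. If $X_m$ is smooth, we use proposition \ref{versal} and the infinitesimal Torelli theorem.

Otherwise $X_m$ has nodes, and each smoothing parameter $c$ is a local equation of $E$. The period over the vanishing cycle $S^3$ or $\mathbb{RP}^3$ is $c$ times a unit. So this cycle is nonzero in rational homology, and the Picard-Lefschetz formula gives the first statement. The invariant periods are single valued and of at most logarithmic growth, hence holomorphic.

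Let $\pi:\widetilde X\to X_m$ be the blow-up of the nodes. The exceptional divisors are copies of $\p^1\times\p^1$, so $H^3(\widetilde X)$ injects into the cohomology of the smooth locus of $X_m$. Cycles in the smooth locus are invariant. In particular some invariant period is nonzero. Because of the vanishing period, a tangent vector killed by the period map is tangent to $E$. Along $E$ the family is locally trivial, and the derivative of $\Omega$ modulo $\Omega$ is the image of the Kodaira-Spencer class under
\[H^1(X_m,T_{X_m})\cong H^1(X_m,\pi_*\Omega^2_{\widetilde X})\hookrightarrow H^1(\widetilde X,\Omega^2_{\widetilde X}).\]
The first map is contraction with $\Omega$. It is an isomorphism because vector fields lift to $\widetilde X$. So the vector is zero by proposition \ref{versal}.
\end{proof}

\subsection{Automorphisms of the discriminants}

\begin{lem}\label{rigid}
For the types in (\ref{six}), an automorphism of $\p(V_a)$ that preserves $\Delta_a$ is the identity. The same holds for $b$.
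\end{lem}
\begin{proof}
If $\p(V_a)$ is not a point, then $(2d,a)$ is $(6,2)$, $(6,1)$ or $(8,1)$. The automorphism lifts to a graded automorphism of $V_a$, unique up to $\Gm$.

For $2d=6$ write $S=\{q=f=0\}\subset\p^4$ with $q$ nondegenerate, and put $P(s,\mu)=f(s)-\mu q(s)$. The cubic fourfold $P=0$ has one singular point, and the lines through it are parameterized by $S$. As $(S,h)$ has no automorphisms and the projection from this point is birational, the cubic has no projective automorphisms.

{\it Case $(6,2)$.} Here $Y_\varphi=\{q+cx=f+x\ell=0\}$, with $\ell$ linear. For $c\ne0$ this is the cubic $cf=q\ell$. It is singular exactly when the hyperplane $c\mu=\ell$ is tangent to $P=0$ at a point with $q\neq0$. So the only nonlinear component of $\Delta_2$ is the dual variety of $P=0$, and we conclude by biduality.

{\it Case $(6,1)$.} The affine equations are $q+c=0$ and $f+r+\ell+e=0$. Here $r$ lies in a fixed complement to $q$ among quadratic forms. The weights of $r$, $v=(\ell,-c)$ and $e$ are $1$, $2$ and $3$. With $p=(s,\mu)$, a dense subset of the discriminant is parameterized by
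\[v=-\nabla(P+r)(p),\qquad e=-(P+r)(p)-v\cdot p.\]
For fixed $r$ we have $de=-p\cdot dv$, so the tangent hyperplane determines $p$. A graded automorphism has the form
\[(r,v,e)\mapsto(Ar,\ Lv+Q(r),\ \beta e+J(r)\cdot v+K(r)),\]
with $A,L,J$ linear. If it preserves the discriminant, it sends $p$ to $p'$ with $L^Tp'=\beta p-J(r)$, and
\[(P+Ar)(p')=\beta(P+r)(p)-Q(r)\cdot p'-K(r).\]
The terms cubic in $p$ show that $L$ is scalar, and using $\Gm$ we may assume $L=1$ and $\beta=1$. Write $J(r)=(\sigma,\mu_0)$. The quadratic terms give
\[Ar-r=\partial_\sigma f-\mu\,\partial_\sigma q-\mu_0q.\]
Hence $\sigma=0$, then $\mu_0=0$ and $A=1$. It follows that $Q=0$ and $K=0$.

{\it Case $(8,1)$.} The affine equations are $q_\nu+\ell_\nu+c_\nu=0$ for $\nu=1,2,3$. Here $\ell$ lies in a fixed complement to the triples $(\partial_\sigma q_\nu)$. For $\lambda\in\C^3$ put $q_\lambda=\sum\lambda_\nu q_\nu$ and $\ell_\lambda=\sum\lambda_\nu\ell_\nu$. For general $\ell$, the discriminant in the space of $c$ is the surface with tangent planes
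\[\lambda\cdot c=\rho_\ell(\lambda),\qquad \rho_\ell(\lambda)=\tfrac14\,\ell_\lambda^Tq_\lambda^{-1}\ell_\lambda.\]
If $(\ell,c)\mapsto(A\ell,Lc+Q(\ell))$ preserves it, then
\[\rho_{A\ell}(\lambda)=\rho_\ell(L^T\lambda)+\lambda\cdot Q(\ell).\]
The polar part of $\rho_\ell$ along the smooth sextic $\det q_\lambda=0$ is given by the square of $\ell_\lambda|_{\ker q_\lambda}$. This restriction determines $\ell$. Indeed, if it vanishes, then $q_\lambda^{-1}\ell_\lambda$ is regular of degree zero, hence constant, and $\ell=0$ by the choice of the complement. So $L^T$ preserves the sextic. The sextic is general, so $L$ is scalar and we may assume $L=1$. Then $A=\pm1$ and $Q=0$. This is the action of $\pm1\in\Gm$.
\end{proof}

\section{Degenerations with a K3 surface of Picard number one}

In this section we recover the central fibre of a degeneration from its limit Hodge structure.

\begin{thm}\label{deg}
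Consider a smooth projective family of Calabi-Yau threefolds with $b_2=1$ over a punctured algebraic curve. Suppose that at the puncture $N^2=0$, $NF^3\neq0$, and $\Gr_4^W$ is an irreducible rational Hodge structure of dimension $21$. Then there is a K3 surface $S$ with $\Pic S=\Z h$ and $T(S)(-1)\cong\Gr^W_4$. After a finite base change, the family extends to a flat projective family whose central fibre is one of the following:
\begin{enumerate}
\item[(I)] $\Proj R[x,y]/(xy-g)$, with $\deg x=a$, $\deg y=b$ and $0\neq g\in R_{a+b}$;
\item[(II)] the hypersurface $w^2=y^2f_6(s)$ in $\p(1,1,1,a,a+3)$, where $S$ is the double plane branched along $f_6=0$.
\end{enumerate}
Here $a$ and $b$ are positive integers and $R=\bigoplus_kH^0(S,kh)$.
\end{thm}

\begin{lem}\label{mmp}
There is a K3 surface $S$ as above and, after a base change, a projective extension of the family with integral semi-log canonical central fibre $X_0$. The function field of $X_0$ is $\C(S)(z)$, and its dualizing sheaf is generated by $\omega_S\wedge dz/z$. Moreover $H^1(\cO_{X_0})=0$ and $X_0$ has Picard number one.
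\end{lem}
\begin{proof}
By semistable reduction and \cite[thm. 1.1]{Fu} there is a model $\mathcal Y$ with trivial relative canonical class such that $(\mathcal Y,\mathcal Y_0)$ is dlt. The form $\Omega$ has a nonzero residue along each stratum of $\mathcal Y_0$. The assumptions on $N$ thus say that there is a double surface $S$ and no triple curve. So $S$ is a minimal log canonical centre, and it is normal and klt for the different. The different is the polar divisor of the residue $\omega_S$. It is integral, hence zero. So $S$ has canonical singularities and $K_S=0$. The residue gives a nonzero morphism from $\Gr_4^W(1)$ to the transcendental cohomology of the minimal resolution. The latter therefore has dimension $21$, and $S$ is a smooth K3 surface of Picard number one.

After a base change of degree two, the family is $x_1x_2=\tau^2$ at the general point of $S$. Blowing up $S$ gives a crepant divisor $E_0$ of multiplicity one. Its function field is $\C(S)(z)$ with $z=x_1/\tau$, and $\Omega$ restricts to $\omega_S\wedge dz/z$. Extract $E_0$ on a $\Q$-factorial crepant model \cite[cor. 1.4.3]{BCHM}. Let $\Theta$ be the sum of the other components of the central fibre. It is vertical and contains no fibre. By \cite[thm. 1.8]{Bi}, a relative minimal model program for $K+\varepsilon\Theta$ terminates and contracts exactly $\Theta$. The resulting total space is klt, and forms a log canonical pair with its integral central fibre $X_0$. So $X_0$ is semi-log canonical.

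By \cite{KK} the numbers $h^i(\cO)$ are constant in such a family. As $H^2(\cO_{X_0})=0$, every line bundle on $X_0$ extends over $\C[[\tau]]$. On the generic fibre it is numerically proportional to the polarization, so the same holds on $X_0$.
\end{proof}

Let $E$ be the normalization of $X_0$. We identify its prime divisors with valuations of $\C(S)(z)$. A valuation is \emph{horizontal} if it comes from a closed point of $\Spec\C(S)[z^{\pm1}]$. Let $v_0$ and $v_\infty$ be the orders at $z=0$ and $z=\infty$. For an irreducible curve $C\subset S$ and $n\in\Z$ put
\[v_{C,n}\big(\textstyle\sum f_jz^j\big)=\min_j(\ord_Cf_j+nj),\qquad f_j\in\C(S).\]

\begin{lem}\label{val}
The prime divisors of $E$ are:
\begin{enumerate}
\item all horizontal valuations;
\item for each $C$, a nonempty finite set of valuations $v_{C,n}$, equal to $\{v_{C,0}\}$ for almost all $C$;
\item a subset of $\{v_0,v_\infty\}$, which is the conductor.
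\end{enumerate}
\end{lem}
\begin{proof}
The form $\omega_S\wedge dz/z$ has order $-1$ along the conductor and order $0$ along the other divisors of $E$. This order is the discrepancy for the pair $(S\times\p^1,S\times\{0,\infty\})$. An exceptional divisor over $S\times\p^1$ with discrepancy at most $0$ must have centre $C\times\{0\}$ or $C\times\{\infty\}$ for a curve $C$. Adding $C\times\p^1$ to the boundary lowers its discrepancy by its multiplicity along $C\times \p^1$. So this multiplicity is one, and the divisor becomes a log canonical place of a pair with normal crossings at the general point of the centre. It is therefore monomial, that is, some $v_{C,n}$.

A horizontal divisor dominates $S$, so it is not uniruled. Its discrepancy is $0$. If it were exceptional over $E$, it would be exceptional over a $\Q$-factorial dlt modification of $E$, which is a klt variety. Such divisors are uniruled by \cite{HM}. This proves (1).

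A birational map has finitely many exceptional divisors. Finally, if no $v_{C,n}$ occurred for some $C$, all functions on the affine surface $S\setminus C$ would be regular on the projective variety $E$.
\end{proof}

Choose a very ample divisor $L$ on $E$ without horizontal components. This is possible because $\C(S)[z^{\pm1}]$ is factorial. Let $l_{C,n}$ be its coefficients. For real $w$ define a divisor on $S$ by
\[\mathfrak D(w)=\sum_C\min_n(l_{C,n}+nw)\,C,\]
where $n$ runs over the set in lemma \ref{val}(2). By that lemma $H^0(E,kL)$ is spanned by monomials $fz^j$. We call $j/k$ the \emph{weight} of such a section. The conditions on a monomial are
\[\dv f+k\mathfrak D(j/k)\ge0,\]
a lower bound on the weight if $v_0$ is a divisor of $E$, and an upper bound if $v_\infty$ is. The closure of the set of weights is a compact interval $I$.

A monomial that does not vanish on $v_{C,n}$ has a weight at which $n$ attains the minimum. Ratios of such monomials of equal weight restrict to functions on $C$. As $L$ embeds the surface $v_{C,n}$, it follows that
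\begin{equation}\label{active}
\text{each $n$ attains the minimum on a subinterval of $I$ of positive length.}
\end{equation}
The monomials that do not vanish on $v_0$ are those of the least weight $w$. They form $H^0(S,k\mathfrak D(w))$, so the divisor $v_0$ is isomorphic to $S$. The same holds for $v_\infty$, and these two divisors are disjoint.

\begin{lem}\label{pinch}
If $X_0$ is not normal, then $h^2=2$ and $X_0$ is obtained by pinching each component of the conductor along the double cover $S\to\p^2$. In all cases $E$ has Picard number one.
\end{lem}
\begin{proof}
The variety $X_0$ is obtained from $E$ by gluing along an involution of the conductor, nontrivial on each component \cite[\S5.1]{Ko}. If it exchanged $v_0$ and $v_\infty$, the Mayer-Vietoris sequence would give $H^1(\cO_{X_0})\ne0$. The only nontrivial automorphism of a K3 surface of Picard number one is the covering involution in degree two. Every line bundle on such a surface comes from $\p^2$, so every line bundle on $E$ descends to $X_0$.
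\end{proof}

\begin{proof}[Proof of theorem \ref{deg}]
Call $w\in I$ \emph{special} if it is an interior point where $\mathfrak D$ is not linear, or an endpoint that corresponds to a component of the conductor. There is at least one special point. Otherwise $\mathfrak D$ is linear on the whole line by (\ref{active}), and the weights are unbounded.

{\it Step 1: there is only one special point.} Suppose that $w_0$ is a nonspecial point between two special ones. Let $n_C$ attain the minimum for $C$ at $w_0$. Let $E_-$ be the union of the divisors of $E$ among $v_0$ and the $v_{C,n}$ with $n>n_C$. Define $E_+$ in the same way from $v_\infty$ and $n<n_C$. Both are nonempty. Monomials of weight $\ge w_0$ vanish on $E_-$, and those of weight $\le w_0$ vanish on $E_+$. As $L$ has no base points, $E_-\cap E_+=\emptyset$.

Since $\Pic S=\Z$, there are integers $(\alpha,\beta)\neq(0,0)$ and $f\in\C(S)$ with
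\[\textstyle\sum_C(\alpha l_{C,n_C}+\beta n_C)C+\dv f=0.\]
Then $\alpha L+\dv(fz^\beta)=G_-+G_+$, with $G_\pm$ supported on $E_\pm$. The supports are disjoint, so both divisors are Cartier. The divisor $G_-$ has degree zero on curves in $E_+$, so it is numerically trivial by lemma \ref{pinch}. The same holds for $G_+$. Hence $\alpha=0$. The coefficients of $G_-$ are then $\beta(n-n_C)$ and $\beta$. They are nonzero and of the same sign, so $G_-$ is not numerically trivial. This is a contradiction.

{\it Step 2: the equations.} Replacing $L$ by a multiple and adding a multiple of $\dv z$, we may assume that the special point is $0$. Write $\mathfrak D(0)\sim rh$.

Suppose that $0$ is interior. Then $X_0=E$. By (\ref{active}), $\mathfrak D(w)$ equals $\mathfrak D(0)+wD^-$ for $w\le0$ and $\mathfrak D(0)+wD^+$ for $w\ge0$, with integral divisors $D^\pm$. As $I$ is compact, $D^-\sim ah$ and $D^+\sim-bh$ with $a,b>0$. The effective divisor $D^--D^+$ is defined by some $g\in R_{a+b}$. For $j\geq0$ the coefficients of $z^{-j}$ and $z^j$ in $H^0(E,kL)$ are identified with $x^jR_{kr-ja}$ and $y^jR_{kr-jb}$, and the multiplication is given by $xy=g$. So the section ring of $L$ is the $r$-th Veronese subring of $R[x,y]/(xy-g)$. This is case (I).

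Suppose that $0$ is an endpoint. The same computation gives $E=\Proj R[y]$ with $\deg y=a$ and conductor $y=0$. By lemma \ref{pinch}, $X_0=\Proj(\C[s_0,s_1,s_2]+yR[y])$. This ring is generated by $s$, $y$ and $w=y\sqrt{f_6}$, which is case (II).
\end{proof}

\section{The Hodge correspondence and the Torelli theorem}

We can now prove the main theorem, which we restate.

\begin{thm}\label{main}
Let $X$ be a very general member of one of the families (\ref{six}). A Calabi-Yau threefold $X'$ with $b_2=1$ and $H^3(X',\Q)\cong H^3(X,\Q)$ is isomorphic to $X$.
\end{thm}

The plan of the proof is as follows. We let $X$ tend to the vertex $o\in M$. By theorem \ref{deg}, $X'$ tends to the vertex of another space $M'$ (lemma \ref{other}). Equality of Hodge structures gives a correspondence between the two germs. It is finite and \'etale in codimension one, hence an isomorphism $\gamma$ (proposition \ref{iso}). As $\gamma$ preserves the discriminants, it is the identity on $D$ (proposition \ref{onD}). A period computation shows that it is the identity on the normal bundle of $D$ (lemma \ref{normal}), and a monodromy argument finishes the proof.

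In each of the six families $H^3$ is spanned by vanishing cycles that are conjugate up to sign \cite{Be1,CT}. So the monodromy group is Zariski dense in the symplectic group \cite[4.4.1]{De}. In particular the Hodge structure of a very general member has only scalar endomorphisms, and its polarization is unique up to a scalar.

\subsection{The correspondence $\Gamma$}

Calabi-Yau threefolds form countably many algebraic families. By \cite{CDK}, the triples $(X,X',u)$, where $u$ is an isomorphism of rational Hodge structures, are parameterized by countably many irreducible varieties $Z$ on which $u$ is flat. For very general $X$ only those $Z$ occur that dominate the moduli of $X$. We fix such a $Z$ and show that $X_z\cong X'_z$ for all $z\in Z$. By the Matsusaka-Mumford theorem the scheme of polarized isomorphisms is finite over $Z$. So it is enough to treat general $z$, and we may replace $Z$ by any variety that dominates it.

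Let $M$ be of the type given in (\ref{six}), with $S=S_o$ very general. The relation $T(S')\cong T(S)$ is given by countably many correspondences between period domains. So we may assume that every K3 surface $S'$ satisfying it is general enough for the first section to apply. By proposition \ref{versal} we may assume that the family $X_z$ is induced by a dominant morphism $Z\to M$.

\begin{lem}\label{other}
There is a space $M'$ of admissible type, with vertex $o'$, and an irreducible closed subvariety $\Gamma\subset M\times M'$ through $(o,o')$ whose general point represents $(X_z,X'_z)$ for general $z\in Z$. Moreover $\dim\Gamma=\dim M=\dim M'$.
\end{lem}
\begin{proof}
Take a punctured algebraic curve in $Z$ whose image in $\Mt$ tends to a very general point of $D_o$. By proposition \ref{arcs}(3), the family $X'$ over this curve satisfies the assumptions of theorem \ref{deg}. By lemma \ref{lift} it comes formally from a graded deformation of the ring of $X_0$.

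Suppose that we are in case (II). Then $X'$ is a hypersurface of degree $2a+6$ in $\p(1,1,1,a,a+3)$. By lemma \ref{lift} it avoids the points with nontrivial stabilizer. The coordinate point of $y$ gives $a\mid 6$, and the line $s=0$ gives $3\nmid a$. If $a=2$, then $h^{2,1}(X')=145$, which does not occur in (\ref{six}). So $a=1$, $h^{2,1}=149$, and $M$ has type $(4;4,4)$. Then $Y_\varphi\cong Y_\psi\cong\p^3$ and $\Gr_3^W=H^1(C_g)(-1)$. This Hodge structure has dimension $258$. It is irreducible, because $C_g$ is a very general hyperplane section of a regular surface. On the other hand $X_0$ has the isolated singularity $w^2=f_6$. Its Milnor number is $125$ and its intersection form has rank $125-21=104$. The restriction from the limit $H^3$ to the Milnor fibre is a morphism of mixed Hodge structures \cite{St}, of rank between $104$ and $125$. As $\Gr_2^W$ and $\Gr^W_4$ have total dimension $42$, we get a quotient of $\Gr_3^W$ of dimension between $62$ and $125$. This is a contradiction.

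So we are in case (I). Let $\cN'$ and $M'$ be constructed from the surface and the integers given by theorem \ref{deg}. By proposition \ref{versal} the formal family is induced by an arc in $\cN'$ through $(0,0,g)$, and this point lies over $o'$. The type is admissible by corollary \ref{list}. Consider the scheme of triples consisting of $z\in Z$, a point of $\cN'$, and an isomorphism of the corresponding threefold with $X'_z$. By versality it is smooth over $Z$, so each of its components dominates $Z$. Our punctured arc lies in one of them. We let $\Gamma$ be the closure of its image in $M\times M'$. The dimensions agree by (\ref{h21}) and the infinitesimal Torelli theorem.
\end{proof}

At a very general point of $\Gamma$ the isomorphism $u$ is unique up to a rational scalar, and it multiplies the intersection form by a constant. After fixing this constant, $u$ is a flat isomorphism, defined up to sign, over the part of the smooth locus of $\Gamma$ where both families are defined and smooth.

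\begin{prop}\label{iso}
Each analytic branch of $\Gamma$ at $(o,o')$ is the graph of an isomorphism $\gamma:(M,o)\to(M',o')$. It lifts to an isomorphism of $\Mt$ with $\Mt'$ over these germs.
\end{prop}
\begin{proof}
Every point $(m,m')\in\Gamma$ near $(o,o')$ is the centre of an arc along which the two variations are isomorphic. By proposition \ref{arcs}, each of the conditions $m\in B$ and $m'\in B'$ is equivalent to $NF^3\neq0$. If they hold, then $T(S_m)\cong T(S'_{m'})$. So the fibres of $\Gamma$ over $o$ and over $o'$ are countable near $(o,o')$, hence discrete. The normalization $\widetilde\Gamma$ of a branch is therefore finite and surjective over both germs.

Take a general point of a prime divisor of $\widetilde\Gamma$. Its images $m$ and $m'$ are general points of divisors. Both local monodromies are unipotent, so $u$ is single valued around the divisor and identifies the invariant cycles. By proposition \ref{imm}, neighbourhoods of $m$ and $m'$ are embedded in the same projective space, and the two resulting maps from $\widetilde\Gamma$ agree. So the image of $\widetilde\Gamma$ in $M\times M'$ is locally the graph of an isomorphism. Hence both projections of $\widetilde\Gamma$ are \'etale in codimension one. The smooth loci of the two germs are simply connected, so by purity both projections are isomorphisms. This defines $\gamma$, and $\gamma(B)=B'$.

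We have
\begin{equation}\label{cu}
\gamma^*\Omega'=c\cdot u\Omega.
\end{equation}
By proposition \ref{imm}, $c^2$ is holomorphic and nonzero outside codimension two, hence everywhere. Let $e$ and $e'$ be the numbers attached by proposition \ref{arcs}(2) to an arc with centre $m\in B$ and to its image. By (\ref{cu}), $e'/e$ depends only on $m$, and continuously. It is rational, hence constant. By the valuative criterion $I_k$ and $\gamma^*I'_{k'}$ have the same integral closure for suitable $k$ and $k'$. So they have the same normalized blow-up.
\end{proof}

\subsection{The map $\gamma$ is the identity}

\begin{prop}\label{onD}
We may take $(M',o')=(M,o)$. After composing $\gamma$, if necessary, with the exchange of $x$ and $y$ when $a=b$, it is the identity on $D$.
\end{prop}
\begin{proof}
The map $\gamma$ preserves the divisors with nontrivial monodromy. By proposition \ref{imm} and lemma \ref{nodes}, the isomorphism $D_o\to D'_{o'}$ therefore preserves the union of the three discriminants. An isomorphism of products of weighted projective spaces permutes the rays of the nef cone, so it is a product of isomorphisms of the factors.

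For the types (\ref{six}), $\p(R_{a+b})$ has dimension $76$, $49$, $28$, $13$, $17$ or $129$. For admissible types, $\p(V_a)$ has dimension $0$, $2$, $5$, $10$, $14$, $20$ or $30$. So $\p(R_{a+b})$ is mapped to $\p(R'_{a'+b'})$, and $S^\vee$ to $S'^\vee$. By biduality $(S,(a+b)h)\cong(S',(a'+b')h')$. The dimensions of the other factors give $\{a,b\}=\{a',b'\}$. We may thus choose $M'=M$ in lemma \ref{other}.

The surface $(S,h)$ has no automorphisms. So $\gamma$ is the identity on $\p(R_{a+b})$. After the exchange, it is the identity on the other two factors by lemma \ref{rigid}. The same argument applies to all $m\in B$ near $o$. It gives $S_{\gamma(m)}\cong S_m$ as polarized surfaces, so $\gamma(m)=m$, and it shows that $\gamma$ is the identity on $D_m$.
\end{proof}

Near a general point of $D$ we choose a slice for the torus action, with coordinates $(\mathbf z,t)$. Then
\[\gamma^*\mathbf z=\mathbf z+O(t),\qquad \gamma^*t=\zeta(\mathbf z)\,t+O(t^2).\]

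\begin{lem}\label{normal}
We have $\zeta=1$.
\end{lem}
\begin{proof}
Let $N$ be the logarithm of the monodromy around $D$. Let $\Pi$ be the image of $\Omega$ in the trivial local system $H^3/\ker N\cong H^2(S,\C)_{\rm prim}$. Its value on a primitive cycle $\sigma\subset S$ is the period over the circle bundle above $\sigma$ in the neck (\ref{neck}).

We compute it from (\ref{eqs}), with $tg$ in place of $g$. Let $\eta$ be the contraction of $ds_0\wedge\dots\wedge ds_{d+1}$ with the Euler field. Up to a constant, the period is the integral of
\[\frac{\eta\wedge dx\wedge dy}{(xy-tg)\prod_\nu(f_\nu+\varphi^\nu+\psi^\nu)}\]
over the product of the Leray tube around $\sigma$ and a small torus $|x|=|y|=\varepsilon$. Expanding $(xy-tg)^{-1}$ in powers of $t$ gives $\Pi=\omega+t\Pi_1+O(t^2)$, where
\[\omega=\mathrm{Res}\,\frac{\eta}{\prod f_\nu},\qquad
\Pi_1=\mathrm{Res}\ g\,\partial_x\partial_y\Big|_{x=y=0}\frac{\eta}{\prod(f_\nu+\varphi^\nu+\psi^\nu)}.\]
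For the intersection form of $S$ we get
\[(\Pi,\Pi)=2t\,(\omega,\Pi_1)+O(t^2).\]

We claim that $(\omega,\Pi_1)$ is not identically zero. Changing $g$ by a multiple of some $f_\nu$ lowers the order of the pole and changes $\Pi_1$ by an element of $F^1$. So $(\omega,\Pi_1)$ does not depend on the lift of $g$, and we may take $g=g_1g_2$ with $\deg g_1=a$ and $\deg g_2=b$. Then $\theta_1=g_1\varphi_1$ and $\theta_2=g_2\psi_1$ are variations of the equations of $S$, and $\Pi_1=\partial_{\theta_1}\partial_{\theta_2}\omega$. Hence
\[(\omega,\Pi_1)=-(\partial_{\theta_1}\omega,\partial_{\theta_2}\omega),\]
which is the nondegenerate pairing on $T^1_0\cong H^{1,1}_{\rm prim}$. The classes $\theta_1$ span $T^1_0$. This is clear when $a\le\deg f_\nu$ for all $\nu$. In the remaining case $(2d,a)=(6,3)$ it holds because a smooth quadric is rigid. The same is true for $\theta_2$, and the claim follows.

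The automorphism $u$ commutes with $N$. So it induces an automorphism of the Hodge structure $T(S)$, which is a scalar because $S$ is very general. By (\ref{cu}), $\gamma^*\Pi=c_1\Pi$ for a holomorphic function $c_1$. As $\gamma$ is the identity on $D$, we have $c_1=1+O(t)$. Comparing the coefficients of $t$ in $\gamma^*(\Pi,\Pi)=c_1^2(\Pi,\Pi)$ gives $\zeta=1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
In a flat basis, $\Omega$ is a vector with entries in $\C\{\mathbf z\}[[t]][\log t]$. By lemma \ref{normal}, $\gamma^*$ acts on this ring with $\gamma^*\log t=\log t+O(t)$, and $\gamma^*-1$ raises the order in $t$. So $\gamma^*=\exp\xi$ for a formal vector field $\xi$. Iterating (\ref{cu}) we get
\[\exp(n\xi)\Omega\wedge u^n\Omega=0\qquad\text{for all }n\ge0.\]
The matrix $u$ is a symplectic similitude. Write its Jordan decomposition as $u=u_s\exp U$, with $U\in\mathfrak{sp}(H^3)$. In the identity above, the coefficient of each power of $t$ is a sum of terms $\alpha^nP_\alpha(n)$, where $\alpha$ runs over the eigenvalues of $u_s$ and $P_\alpha$ is a polynomial. Each $P_\alpha$ must vanish. Adding them we obtain $\exp(n\xi)\Omega\wedge\exp(nU)\Omega=0$ identically in $n$. The term linear in $n$ gives
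\[(\xi\Omega-U\Omega)\wedge\Omega=0.\]

By Griffiths transversality $\langle\Omega,\xi\Omega\rangle=0$. So the quadratic form $v\mapsto\langle v,Uv\rangle$ vanishes on the period vector. By analytic continuation, the quadratic forms with this property make up a proper subspace of $\mathrm{Sym}^2(H^3)^*$ that is invariant under the global monodromy. This representation of the symplectic group is irreducible, so $U=0$. Thus $\xi\Omega\wedge\Omega=0$, and the infinitesimal Torelli theorem gives $\xi=0$.

So $\gamma$ is the identity. As $\Gamma$ is irreducible, it is the diagonal or the graph of the exchange of $x$ and $y$. In both cases $X_z\cong X'_z$ for general $z$, which proves the theorem.
\end{proof}

\begin{rem}
The theorem fails if $X'$ is allowed to have nodes. The double octic of a general web of quadrics has $84$ nodes and $b_2=1$. Its resolution has the rational Hodge structure of the base locus \cite{Na}, but is not birational to it \cite{Mi}. We do not know whether the assumption $b_2(X')=1$ can be removed, or whether every smooth member of these families is determined by its integral polarized Hodge structure.
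\end{rem}

\begin{rem}
A very general member of the six families has no Fourier-Mukai partner other than itself. Indeed, a partner is a threefold with trivial canonical bundle and the same Hodge numbers \cite{PS}, and the equivalence identifies the rational Hodge structures on $H^3$.
\end{rem}

\end{document}
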